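\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{epigraph}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

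\title[Integral representations for triangle-free Artin groups]{Faithful integral representations for all triangle-free Artin groups and even Artin groups of FC type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every Artin group whose defining graph has no triangles embeds in $\GL_n(\Z)$ for some $n$, whatever the labels. So does every locally reducible Artin group of FC type, and in particular every even one. In all these groups the parabolic subgroups are separable. The proofs rest on a linearity criterion for groups acting, not necessarily properly, on CAT(0) cube complexes. Its input is a family of counting functions which play the role of quasicocycles, with a defect of finite rank in place of a bounded one.
\end{abstract}

\maketitle

\epigraph{\dots\ curvo dinoscere rectum\\ atque inter silvas Academi quaerere verum.}{Horace, \emph{Epistulae}, II 2}

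\section*{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $S$, in which each edge $\{s,t\}$ carries an integer label $m_{st}\ge 2$. The \emph{Artin group} $A_\Gamma$ is generated by $S$, with one relation $sts\cdots=tst\cdots$ for each edge, both sides having length $m_{st}$. Adding the relations $s^2=1$ gives a Coxeter group, which is always linear by a theorem of Tits. Which Artin groups are linear is a long-standing problem; see \cite{Charney_problems}.

Linearity is known in a few families. Bigelow and Krammer proved it for braid groups \cite{Bigelow,Krammer}, and Cohen--Wales and Digne extended it to all groups of spherical type \cite{CohenWales,Digne}. The Euclidean types $\widetilde A_n$ and $\widetilde C_n$ embed in braid groups \cite{Allcock}. Right-angled Artin groups are linear over $\Z$ \cite{HsuWise,DavisJanuszkiewicz}. So is $A_\Gamma$ when $\Gamma$ is a tree, since it is then the fundamental group of a graph manifold with boundary \cite{Brunner,PrzytyckiWise}. Once $\Gamma$ has cycles and odd labels the picture is much poorer: we know of no earlier proof of linearity for the pentagon with all labels equal to $3$.

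We settle the problem for all graphs without triangles, and for a class of groups of unbounded dimension.

\begin{thmintro}\label{thm:main}
Suppose that every triangle of $\Gamma$ has at least two edges labelled $2$. Then $A_\Gamma$ embeds in $\GL_n(\Z)$ for some $n$. In particular this holds whenever $\Gamma$ is triangle-free.
\end{thmintro}

\noindent Recall that $A_\Gamma$ has \emph{FC type} if every clique of $\Gamma$ generates a finite Coxeter group. The groups in Theorem~\ref{thm:main} are exactly those of FC type which are \emph{locally reducible} in the sense of Charney \cite{Charney_Tits}. They include all two-dimensional Artin groups of FC type and all even Artin groups of FC type. The representation is explicit, and $n\le 10d|S|^2$, where $d$ is the degree of the number field generated by $\sqrt5$ and the numbers $2\cos(\pi/m_{st})$.

The representation also recognises the \emph{standard parabolic subgroups} $A_Y=\langle Y\rangle$, for $Y\subseteq S$.

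\begin{corintro}\label{cor:main}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. Then $A_\Gamma$ is residually finite, Hopfian, and virtually residually $p$ for every prime $p$. Every standard parabolic subgroup of $A_\Gamma$ is separable.
\end{corintro}

\subsection*{Methods and tools}
Our method is loosely analogous to Mangioni's construction of new coarse medians \cite{Mangioni}. He replaces the quasicocycle $\phi$ measuring a Dehn twist by $\phi+\lambda\psi$, where $\psi$ is a counting quasimorphism. Two features make this work. The new function still measures the twist, while ignoring the subgroups supported on smaller pieces. Moreover, the correction $\lambda\psi$ vanishes on elliptic subgroups, so it can be inserted without disturbing the rest of the structure.

Both features have counterparts in our linear representations. A bounded error is of no use when one wants a homomorphism, so we ask for errors of \emph{finite rank} instead.

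\subsubsection*{Counting functions with defect of finite rank}
From the Burau representation we extract a matrix-valued function $\Theta$ on $A_\Gamma$ satisfying
\[\Theta(gh)-\Theta(g)-\Theta(h)=\Theta(g)\,B\,\Theta(h)\]
for a fixed matrix $B$. Its $(s,s')$ entry is a weighted count of the subwords which begin with $s$ and end with $s'$. This entry ignores $A_{S-s}$ on the left and $A_{S-s'}$ on the right, and yet it measures the centre of any dihedral parabolic subgroup containing $s$ and $s'$. Proposition~\ref{prop:detection} determines exactly where it vanishes on such a subgroup.

\subsubsection*{Deforming along hyperplanes}
The group $A_\Gamma$ acts on a CAT(0) cube complex, its Deligne complex, and the entries of $\Theta$ descend to a function $\kappa$ on pairs of hyperplanes. We use $\lambda\kappa$ to attach a reflection to each hyperplane. Multiplying these reflections along geodesics turns a given representation into a new one, $\rho_\lambda$. Up to conjugacy nothing changes on vertex stabilisers, whereas for $\lambda\ge 6$ every hyperplane crossed by a geodesic makes a positive contribution to a matrix coefficient. This step, Theorem~\ref{thm:criterion}, is not specific to Artin groups.

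\subsection*{Where does the method stop?}
We do not decide whether all Artin groups are linear. The hypothesis on triangles is used twice. Outside FC type the cubical Deligne complex is not CAT(0). Within FC type, a clique may generate a braid group on five strands. The Burau representation of that group has a kernel \cite{Bigelow_Burau}, on which $\Theta$ vanishes, so the analogue of Proposition~\ref{prop:detection} is false. To treat all groups of FC type by Theorem~\ref{thm:criterion} one would need a different $\kappa$.

\subsection*{Comparison to previous work}
Residual finiteness was known for many of our groups. Blasco-Garc\'ia, Mart\'inez-P\'erez and Paris proved it for even Artin groups of FC type \cite{BMP}. Goldman proved it when $\Gamma$ has no triangles and no squares with all labels equal to $2$ \cite{Goldman}. Theorem~\ref{thm:main} strengthens both conclusions to linearity over $\Z$ and removes the condition on squares. Jankiewicz proved residual finiteness for certain two-dimensional Artin groups with triangles, which our theorem does not cover \cite{Jankiewicz}.

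Several ingredients come from elsewhere. Quasimorphisms which measure a central element and ignore prescribed cyclic subgroups appear in \cite{HRSS}, and for dihedral Artin groups in \cite{HMS}. The Burau representation of a general Artin group is due to Squier \cite{Squier}, and its faithfulness in rank two is known \cite{LehrerXi}. Reading matrix entries as intersection numbers which should detect disjointness is familiar from braid groups \cite{Bigelow_Burau,Bigelow}.

Multiplying reflections along a path in a cube complex comes from the theory of special groups of Haglund and Wise \cite{HaglundWise}, and the reflections are those of Tits and Vinberg \cite{Vinberg}. In the special case there are finitely many reflections. Here there are infinitely many, and it is the rank of $\kappa$ that keeps the dimension finite.

For actions on trees, bending a representation to make it faithful goes back to Shalen \cite{Shalen}; see \cite{DoubaTsouvalas} for recent work on amalgams, and \cite{Wise,WuYe} for the linearity of graph manifold groups. The closest precedent for our integral statement is the combination theorem of Danciger, Gu\'eritaud and Kassel \cite{DGK}, which shows that free products of $\Z$-linear groups are $\Z$-linear. Like them, we gain positivity by passing to squares.

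\subsection*{Outline of the article}
Section~\ref{sec:background} recalls what we need about cube complexes, the Deligne complex, Hecke groups, and kernels of finite rank. Section~\ref{sec:criterion} proves the linearity criterion under Assumption~\ref{ass}. Section~\ref{sec:applications} builds $\Theta$, verifies the assumption for Artin groups, and deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\section{Background}\label{sec:background}

\subsection{CAT(0) cube complexes}
We use the following standard facts; see \cite{Sageev,Hagen}. Each hyperplane of a CAT(0) cube complex bounds two halfspaces. A geodesic edge path crosses exactly the hyperplanes separating its endpoints, once each. Two hyperplanes \emph{cross} if they are dual to adjacent sides of a square, or equivalently if all four intersections of their halfspaces are non-empty. They \emph{osculate} if they are distinct, do not cross, and are dual to edges with a common vertex. Two distinct hyperplanes which do not cross, and are not separated by a third one, osculate.

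\begin{lem}\label{lem:order}
Let a geodesic edge path cross $H_1,\dots,H_N$ in this order. Write $j\prec i$ if $j<i$ and $H_j$ does not cross $H_i$. Then $\prec$ is a strict partial order. If $k$ is $\prec$-maximal in $\{j\mid j\prec i\}$, then $H_k$ and $H_i$ osculate.
\end{lem}

\begin{proof}
Let $\mathfrak h_i$ be the halfspace of $H_i$ containing the initial vertex. For $j<i$, the path meets all four intersections of halfspaces of $H_j$ and $H_i$ except $\mathfrak h_j-\mathfrak h_i$. Hence $j\prec i$ if and only if $\mathfrak h_j\subsetneq\mathfrak h_i$, which proves the first assertion. A hyperplane separating $H_k$ from $H_i$ would be some $H_l$ with $k\prec l\prec i$, against the maximality of $k$.
\end{proof}

\subsection{The Deligne complex}
From now on $\Gamma$ satisfies the hypothesis of Theorem~\ref{thm:main}. We write $Y-s$ for $Y-\{s\}$, and count the empty set as a clique. A \emph{block} is either a single vertex of $\Gamma$ or an edge with label at least $3$. Inside a clique $T$, two edges with labels at least $3$ cannot share a vertex. So $T$ is partitioned into blocks, and generators in different parts commute. In particular the cliques are exactly the subsets of $S$ generating finite Coxeter groups, and $A_\Gamma$ has FC type.

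The \emph{Deligne complex} $D_\Gamma$ has a vertex for each coset $gA_T$, where $g\in A_\Gamma$ and $T$ is a clique. For cliques $T\subseteq T'$, the cosets $gA_Y$ with $T\subseteq Y\subseteq T'$ span a cube, denoted $[gA_T,gA_{T'}]$. The group acts by left multiplication, and the vertex $o=A_\emptyset$ has trivial stabiliser.

\begin{thm}[{\cite[Theorem 4.3.5]{CharneyDavis}}]\label{thm:CD}
If $A_\Gamma$ has FC type, then $D_\Gamma$ is a CAT(0) cube complex.
\end{thm}

\noindent Let $H(g,s)$ be the hyperplane dual to the edge $[gA_\emptyset,gA_{\{s\}}]$. We call $s$ its \emph{type}. Note that $hH(g,s)=H(hg,s)$.

\begin{lem}\label{lem:hyperplanes}
The hyperplanes of $D_\Gamma$ have the following properties.
\begin{enumerate}
\item\label{it:param} Each is of the form $H(g,s)$, and it determines $s$ and the coset $gA_{S-s}$.
\item\label{it:cross} A crossing pair has the form $H(g,s)$, $H(g,s')$, with $s$ and $s'$ adjacent in $\Gamma$.
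\item\label{it:osc} An osculating pair, taken in either order, has one of these forms:
\begin{itemize}
\item $H(g,s)$, $H(g,s')$, with $s$ and $s'$ distinct and not adjacent;
\item $H(g,s)$, $H(gb,s')$, where $s$ and $s'$ (possibly equal) lie in a block $J$, and $b\in A_J$ does not belong to $A_{J-s}A_{J-s'}$.
\end{itemize}
\item\label{it:parabolic} For $Y\subseteq S$, an element $g$ lies in $A_Y$ if and only if all hyperplanes separating $o$ from $go$ have type in $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s\notin T$. The edge $[gA_T,gA_{T\cup\{s\}}]$ is dual to $H(g,s)$, as one sees in the cube $[gA_\emptyset,gA_{T\cup\{s\}}]$. This edge determines $s$ and $gA_{S-s}$, and opposite sides of a square determine the same pair. This proves \eqref{it:param}. Every square is of the form $[gA_T,gA_{T\cup\{s,s'\}}]$, which proves \eqref{it:cross}.

For \eqref{it:osc}, take edges dual to the two hyperplanes at a common vertex, which after translating is $A_T$. These edges are distinct and do not span a square. Call an edge at $A_T$ ascending or descending according to whether its other endpoint is a larger or a smaller coset.

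A descending edge $[aA_{T-s},A_T]$ and an ascending edge $[A_T,A_{T\cup\{s'\}}]$ span the square $[aA_{T-s},aA_{T\cup\{s'\}}]$, so this case does not occur. Two ascending edges of adjacent types $s,s'$ span $[A_T,A_{T\cup\{s,s'\}}]$. So if both edges ascend, we obtain the first form.

Suppose that both descend, to $aA_{T-s}$ and $a'A_{T-s'}$, where $a,a'\in A_T$. If these cosets had a common element $h$, the edges would coincide or span $[hA_{T-\{s,s'\}},A_T]$. Therefore
\[a^{-1}a'\notin A_{T-s}A_{T-s'}.\]
Let $J$ be the block containing $s$ in the partition of $T$. Write $a^{-1}a'=be=eb$ with $b\in A_J$ and $e\in A_{T-J}$. If $s'\notin J$, then $e\in A_{T-s}$ and $b\in A_{T-s'}$, a contradiction. So $s'\in J$ and $e\in A_{T-s'}$. It follows that $a'A_{T-s'}=abA_{T-s'}$ and that $b\notin A_{J-s}A_{J-s'}$. This is the second form, with $g=a$.

For \eqref{it:parabolic}, the vertices $ho$ and $hs^{\pm1}o$ are joined by two edges of type $s$. So if $g\in A_Y$, some path from $o$ to $go$ crosses only hyperplanes with type in $Y$. Conversely, along any such path starting at $o$, every vertex is by induction a coset $hA_T$ with $h\in A_Y$ and $T\subseteq Y$. Applying this to a geodesic ending at $go$ gives $g\in A_Y$.
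\end{proof}

\subsection{Hecke groups}\label{sec:hecke}
For $m\ge2$, put $c=2\cos(\pi/m)$ and
\[U=\mat{1}{c}{0}{1},\quad \Sigma=\mat{0}{-1}{1}{0},\quad U'=\Sigma U\Sigma^{-1}=\mat{1}{0}{-c}{1},\quad Q=U\Sigma=\mat{c}{-1}{1}{0}.\]
The eigenvalues of $Q$ are $e^{\pm i\pi/m}$, so $Q^m=-I$.

\begin{thm}[\cite{Hecke}]\label{thm:hecke}
For $m\ge3$, the subgroup $G_m\le\PSL_2(\R)$ generated by $U$ and $\Sigma$ has presentation $\langle \Sigma,Q\mid \Sigma^2,Q^m\rangle$. The set $F=\{|\operatorname{Re}z|\le c/2,\ |z|\ge1\}$ is a fundamental domain for its action on the upper half-plane.
\end{thm}

\begin{lem}\label{lem:entries}
Let $m\ge 3$, and let $M=\mat{\alpha}{\beta}{\gamma}{\delta}\in\SL_2(\R)$ represent an element of $G_m$. Then, in $\PSL_2(\R)$,
\begin{align*}
\gamma=0&\ \Rightarrow\ M\in\langle U\rangle, & \beta=0&\ \Rightarrow\ M\in\langle U'\rangle,\\
\alpha=1&\ \Rightarrow\ M\in\langle U'\rangle\langle U\rangle, & \delta=1&\ \Rightarrow\ M\in\langle U\rangle\langle U'\rangle.
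\end{align*}
\end{lem}

\begin{proof}
Let $\Omega$ be the set of points $z$ of the upper half-plane with $|z-jc|>1$ for all $j\in\Z$. It is open and covered by the translates $U^jF$. So $M\Omega\cap\Omega\ne\emptyset$ forces $M\in\langle U\rangle$. If $\gamma=0$, then $M$ sends points of large imaginary part to points of large imaginary part, and hence $M\in\langle U\rangle$.

Suppose that $\gamma=1$. Then $M\Omega$ and $\Omega$ are disjoint open sets, so each misses the closure of the other. The points $-\delta+i$ and $M(-\delta+i)=\alpha+i$ both lie in $\overline\Omega$, and therefore neither lies in $\Omega$. This means that $\alpha=jc$ and $\delta=kc$ for some $j,k\in\Z$, so $M=U^j\Sigma U^k$.

The remaining implications follow by applying these two observations to $\Sigma M\Sigma$, $\Sigma M$ and $M\Sigma$, whose lower left entries are $\beta$, $\alpha$ and $\delta$ respectively.
\end{proof}

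\subsection{Kernels of finite rank}
\begin{defn}
A \emph{kernel} on a set $\Hyp$ is a function $\kappa\colon\Hyp\times\Hyp\to\R$. Its \emph{rank} is the dimension of the real vector space spanned by the functions $\kappa(\cdot,H)$, for $H\in\Hyp$.
\end{defn}

\noindent The rank is at most $r$ exactly when $\kappa(H,H')=\sum_{i=1}^r a_i(H)b_i(H')$ for some functions $a_i,b_i$. It is therefore subadditive under sums and submultiplicative under pointwise products.

\section{Integral representations from cubical actions}\label{sec:criterion}
The goal of this section is the linearity criterion, Theorem~\ref{thm:criterion}. Its hypotheses are the following; note that they involve neither local finiteness nor properness.

\begin{assumption}\label{ass}
A group $G$ acts by cubical automorphisms on a CAT(0) cube complex $X$, with set of hyperplanes $\Hyp$ and base vertex $o$. We are given:
\begin{enumerate}
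\item\label{ass:type} a $G$-invariant map $\type\colon\Hyp\to S$ to a finite set, such that crossing hyperplanes have different types;
\item\label{ass:rank} a $G$-invariant kernel $\kappa$ on $\Hyp$, of finite rank $r$, with values in the non-negative integers.
\end{enumerate}
We require that:
\begin{enumerate}\setcounter{enumi}{2}
\item\label{ass:zero} $\kappa(H,H')=0$ if $H$ and $H'$ are equal or cross;
\item\label{ass:positive} $\kappa(H,H')\ge1$ if $H$ and $H'$ osculate.
\end{enumerate}
\end{assumption}

\noindent The kernel need not be symmetric, and it is allowed to vanish on distant pairs.

\begin{construction}\label{constr}
Let $\Hyp^+=\Hyp\sqcup S$. Each added point $s\in S$ is fixed by $G$ and has type $s$, and we set $\kappa(s,H)=0$ for all $H\in\Hyp$. Let $\chi_s\colon\Hyp^+\to\R$ be the indicator function of the elements of type $s$. Define $V$ as the real span of the functions $\chi_s$ and $\kappa(\cdot,H)$ on $\Hyp^+$. It has dimension at most $r+|S|$, and it contains the constant function $\one=\sum_s\chi_s$.

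Let $L\subseteq V$ be the subgroup of integer-valued functions. It spans $V$. It is also discrete, because restriction to a suitable finite subset of $\Hyp^+$ is injective on $V$. So $L$ is a lattice in $V$. The formula $(\pi(g)f)(K)=f(g^{-1}K)$ defines a representation $\pi$ of $G$ on $V$, which preserves $L$ and fixes $\one$.

Now fix $\lambda\in\R$. For $H\in\Hyp$ and $f\in V$, set
\[u_H=2\chi_{\type(H)}-\lambda\,\kappa(\cdot,H),\qquad R_Hf=f-f(H)\,u_H.\]
By Assumption~\ref{ass}.\eqref{ass:zero} we have $u_H(H)=2$, so $R_H^2=I$. If $H$ and $H'$ cross, then $u_H(H')=u_{H'}(H)=0$ by \eqref{ass:type} and \eqref{ass:zero}, so $R_H$ and $R_{H'}$ commute. By invariance, $\pi(g)R_H\pi(g)^{-1}=R_{gH}$.

Given vertices $x,y$, choose an edge path from $x$ to $y$, let $H_1,\dots,H_N$ be the hyperplanes dual to its successive edges, and put
\[w(x,y)=R_{H_1}\cdots R_{H_N}.\]
This product is unchanged if we delete a backtrack or push the path across a square. As $X$ is simply connected, it depends only on $x$ and $y$. Thus $w(x,y)w(y,z)=w(x,z)$ and $w(gx,gy)=\pi(g)w(x,y)\pi(g)^{-1}$. Finally, define
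\[\rho_\lambda(g)=w(o,go)\,\pi(g).\]
This is a representation of $G$, since
\[\rho_\lambda(g)\rho_\lambda(h)=w(o,go)\,w(go,gho)\,\pi(gh)=\rho_\lambda(gh).\]
If $\lambda\in\Z$, then every $R_H$ preserves $L$, and so does $\rho_\lambda$.
\end{construction}

\begin{rem}
If $g$ fixes a vertex $x$, then $\rho_\lambda(g)=w(o,x)\pi(g)w(o,x)^{-1}$. So on each vertex stabiliser all the $\rho_\lambda$ are conjugate to $\pi$.
\end{rem}

\noindent Distinct hyperplanes of the same type may satisfy $u_H(H')>0$, so the usual positivity theorem for reflection groups does not apply. The next proposition shows that, along a geodesic, the osculating pairs outweigh these terms.

\begin{prop}\label{prop:positivity}
Let $\lambda\ge6$, and let a geodesic edge path cross $H_1,\dots,H_N$ in this order. Then there are real numbers $x_1,\dots,x_N\ge1$ such that
\[R_{H_N}\cdots R_{H_1}\one=\one-\sum_{i=1}^N x_i\,u_{H_i}.\]
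\end{prop}

\begin{proof}
Put $f_0=\one$, $f_i=R_{H_i}f_{i-1}$ and $x_i=f_{i-1}(H_i)$. Then $f_i=\one-\sum_{j\le i}x_ju_{H_j}$, which gives the formula. Evaluating $f_{i-1}$ at $H_i$ gives the recursion
\begin{equation}\label{eq:recursion}
x_i=1+\lambda\sum_{j<i}\kappa(H_i,H_j)\,x_j-2\sum_{\substack{j<i\\ \type(H_j)=\type(H_i)}}x_j.
\end{equation}
Let $\prec$ be the order of Lemma~\ref{lem:order}, and put $y_i=\sum_{j\prec i}x_j$. We prove by induction on $i$ that
\[y_i\ge0\qquad\text{and}\qquad x_i\ge1+y_i.\]
Assume this for all smaller indices. Then $x_j\ge 1$ for $j<i$, so $y_i\ge0$.

Let $P$ be the set, possibly empty, of maximal elements of $\{j\mid j\prec i\}$. Every $j\prec i$ either lies in $P$ or precedes an element of $P$. Hence
\[y_i\le\sum_{k\in P}(x_k+y_k)\le2\sum_{k\in P}x_k.\]
For $k\in P$ the hyperplanes $H_k$ and $H_i$ osculate by Lemma~\ref{lem:order}, so $\kappa(H_i,H_k)\ge1$. As $\kappa$ is non-negative, the first sum in \eqref{eq:recursion} is at least $y_i/2$.

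Hyperplanes of the same type do not cross, so each index $j$ in the second sum satisfies $j\prec i$. That sum is therefore at most $y_i$. We conclude that
\[x_i\ge1+\left(\frac\lambda2-2\right)y_i\ge1+y_i.\qedhere\]
\end{proof}

\begin{thm}\label{thm:criterion}
Under Assumption~\ref{ass}, there are $n\le r+|S|$, a homomorphism $\rho\colon G\to\GL_n(\Z)$, a vector $v\in\Z^n$, and linear forms $\ell_s\colon\Z^n\to\Z$ for $s\in S$, with the following property. For all $g\in G$ and $s\in S$,
\[\ell_s(\rho(g)v)=\ell_s(v)\iff\text{no hyperplane of type $s$ separates $o$ from $go$.}\]
In particular, $\rho$ is faithful if $o$ has trivial stabiliser.
\end{thm}

\begin{proof}
Identify $L$ with $\Z^n$, take $\rho=\rho_6$ and $v=\one$, and let $\ell_s$ be evaluation at the point $s\in\Hyp^+$. Let a geodesic from $go$ to $o$ cross $H_1,\dots,H_N$ in this order. Since $\pi(g)$ fixes $\one$, we have $\rho(g)\one=R_{H_N}\cdots R_{H_1}\one$. Now $u_H(s)$ equals $2$ if $H$ has type $s$, and $0$ otherwise. So Proposition~\ref{prop:positivity} gives
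\[\ell_s(\rho(g)v)=1-2\sum_{\type(H_i)=s}x_i,\]
with every $x_i\ge1$. This equals $\ell_s(v)=1$ exactly when the sum is empty. If $\rho(g)=I$, it follows that no hyperplane separates $o$ from $go$, that is, $go=o$.
\end{proof}

\section{Applications}\label{sec:applications}
We now verify Assumption~\ref{ass} for the action of $A_\Gamma$ on $D_\Gamma$. Fix a total order on $S$. For distinct $s,t\in S$, put $c_{st}=2\cos(\pi/m_{st})$ if $s$ and $t$ are adjacent, and $c_{st}=0$ otherwise. Let $\omega=(1+\sqrt5)/2$. Let $\mathbb K\subseteq\R$ be the field generated by $\omega$ and the $c_{st}$, let $d$ be its degree, and let $\mathcal O$ be its ring of integers. The field $\mathbb K$ is totally real, each $c_{st}$ lies in $\mathcal O$, and $\omega$ is a unit of $\mathcal O$.

\subsection{Counting functions from the Burau representation}
We work with $S\times S$ matrices over the integral domain $\mathcal O[\tau^{\pm1}]$. Let $E_s$ be the matrix whose only non-zero entry is a $1$ in position $(s,s)$. Define $B$ by
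\[B_{ss}=\tau-1,\qquad B_{st}=c_{st}\quad\text{and}\quad B_{ts}=-\tau c_{st}\quad\text{for }s<t.\]
For a matrix $Z$, consider the matrix of twice the size
\[\widehat Z=\mat{I+ZB}{Z}{0}{I}.\]
Multiplying out gives $\widehat Z_1\widehat Z_2=\widehat Z_3$, where $Z_3=Z_1+Z_2+Z_1BZ_2$. In particular $\widehat E_s$ is invertible, and its inverse is $\widehat Z$ for $Z=-\tau^{-1}E_s$. So there is a function $\Theta$ on the free group on $S$ such that $g\mapsto\widehat{\Theta(g)}$ is the homomorphism sending $s$ to $\widehat E_s$. It satisfies $\Theta(1)=0$ and
\begin{equation}\label{eq:cocycle}
\Theta(gh)=\Theta(g)+\Theta(h)+\Theta(g)B\,\Theta(h).
\end{equation}

Let $J=\{s<t\}$ be an edge of $\Gamma$, put $c=c_{st}$, and use a subscript $J$ for $J\times J$ submatrices. If $b$ is a word in $s^{\pm1}$ and $t^{\pm1}$, then by \eqref{eq:cocycle} the matrix $\Theta(b)$ is supported on $J\times J$, and
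\begin{equation}\label{eq:burau}
\sigma(b)=I+\Theta(b)_J\,B_J
\end{equation}
is multiplicative in $b$. This is the Burau representation of rank two. Explicitly,
\[B_J=\mat{\tau-1}{c}{-\tau c}{\tau-1},\qquad\sigma(s)=\mat{\tau}{c}{0}{1},\qquad\sigma(t)=\mat{1}{0}{-\tau c}{\tau}.\]
With $Q$ as in Section~\ref{sec:hecke} for $m=m_{st}$, direct multiplication gives
\begin{equation}\label{eq:Q}
\sigma(st)=-\tau Q^2,\qquad\sigma(s)\,Q=Q\,\sigma(t).
\end{equation}

\begin{lem}\label{lem:theta}
The function $\Theta$ descends to $A_\Gamma$. Moreover, for all $s,s'\in S$ and $g\in A_\Gamma$,
\[\Theta(hgh')_{ss'}=\Theta(g)_{ss'}\qquad\text{whenever }h\in A_{S-s}\text{ and }h'\in A_{S-s'}.\]
\end{lem}

\begin{proof}
Let $J=\{s<t\}$ be an edge with label $m$. We must check that $\Theta$ takes the same value on the two sides of the corresponding relation. Since $\det B_J=(\tau-1)^2+\tau c^2\neq0$, by \eqref{eq:burau} it suffices to check this for $\sigma$. We use \eqref{eq:Q} and $Q^m=-I$.

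If $m=2k$, then $\sigma(st)^k$ is scalar, so it equals its conjugate $\sigma(ts)^k$. If $m=2k+1$, then $\sigma(st)^k$ is a scalar multiple of $Q^{-1}$, so $\sigma(st)^k\sigma(s)=\sigma(t)\sigma(st)^k$. In both cases the relation holds.

For the second statement, row $s$ of $\Theta(h)$ and column $s'$ of $\Theta(h')$ vanish, by \eqref{eq:cocycle} and induction on word length. Two more applications of \eqref{eq:cocycle} give the equality.
\end{proof}

\begin{rem}
For a positive word $g=s_1\cdots s_N$, expanding \eqref{eq:cocycle} shows that $\Theta(g)_{ss'}$ counts the subsequences of letters which begin with $s$ and end with $s'$. Each is weighted by the product of the entries of $B$ over its pairs of consecutive letters.
\end{rem}

\subsection{Dihedral parabolic subgroups}
For $a\in\{1,\omega\}$, let $\Theta^a(g)$ be the matrix over $\mathcal O$ obtained from $\Theta(g)$ by setting $\tau=a$. The value $\tau=1$ will locate an element modulo the centre, and $\tau=\omega$ will measure the central direction.

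\begin{prop}\label{prop:detection}
Let $J$ be a block, let $p,p'\in J$, and let $b\in A_J$. If $\Theta^1(b)_{pp'}=\Theta^\omega(b)_{pp'}=0$, then $b\in A_{J-p}A_{J-p'}$.
\end{prop}

\begin{proof}
If $J=\{s\}$, then $B_{ss}$ vanishes at $\tau=1$. So \eqref{eq:cocycle} gives $\Theta^1(s^j)_{ss}=j$, and the statement follows.

Now let $J=\{s<t\}$ have label $m\ge3$, so that $c>0$. We lift $b$ to the abstract Artin group $A$ of this edge and work there. Put $e=m$ if $m$ is odd and $e=m/2$ if $m$ is even. The element $z=(st)^e$ is central in $A$, and $\sigma(z)=\pm\tau^eI$ by \eqref{eq:Q}. Setting $\tau=1$ in $\sigma$ gives a homomorphism $\bar\sigma\colon A\to G_m$, with $\bar\sigma(s)=U=Q\Sigma$ and $\bar\sigma(t)=U'=\Sigma Q$.

\begin{claim}\label{claim:kernel}
The kernel of $\bar\sigma$ is $\langle z\rangle$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:kernel}]
Let $m=2k+1$. With $x=(st)^ks$ and $y=st$ we have the usual presentation $A=\langle x,y\mid x^2=y^m\rangle$, so $A/\langle z\rangle=\langle x,y\mid x^2,y^m\rangle$. Now $\bar\sigma(x)=\Sigma$, and $\bar\sigma(y)=Q^2$ generates $\langle Q\rangle$. So $\bar\sigma$ induces an isomorphism $A/\langle z\rangle\to G_m$ by Theorem~\ref{thm:hecke}.

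Let $m=2k$. Then $A/\langle z\rangle=\langle s,t\mid(st)^k\rangle$. Apply the Reidemeister--Schreier method, with transversal $\{1,\Sigma\}$, to the subgroup of words of even length in $\langle\Sigma,Q\mid\Sigma^2,Q^{2k}\rangle$. It is generated by $Q\Sigma$ and $\Sigma Q$, subject to the single relation $(Q\Sigma\cdot\Sigma Q)^k=1$. So $\bar\sigma$ induces an isomorphism from $A/\langle z\rangle$ onto this subgroup.
\end{proof}

At $\tau=1$, equation \eqref{eq:burau} reads
\[\sigma(b)|_{\tau=1}=\mat{1-c\,\Theta^1(b)_{st}}{c\,\Theta^1(b)_{ss}}{-c\,\Theta^1(b)_{tt}}{1+c\,\Theta^1(b)_{ts}}.\]
Since $\Theta^1(b)_{pp'}=0$, Lemma~\ref{lem:entries} applies. For $(p,p')$ equal to $(t,t)$, $(s,s)$, $(s,t)$ or $(t,s)$, it places $\bar\sigma(b)$ in the image of $\langle s\rangle$, $\langle t\rangle$, $\langle t\rangle\langle s\rangle$ or $\langle s\rangle\langle t\rangle$ respectively. In each case this is the image of $A_{J-p}A_{J-p'}$. By Claim~\ref{claim:kernel},
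\[b\in A_{J-p}\,z^j\,A_{J-p'}\qquad\text{for some }j\in\Z.\]

Now set $\tau=\omega$. Then $\det B_J>0$ and all four entries of $B_J$ are non-zero, so all four entries of $B_J^{-1}$ are non-zero. Lemma~\ref{lem:theta} and \eqref{eq:burau} give
\[0=\Theta^\omega(b)_{pp'}=\Theta^\omega(z^j)_{pp'}=\bigl((\pm\omega^e)^j-1\bigr)\,(B_J^{-1})_{pp'}.\]
As $\omega>1$, this forces $j=0$.
\end{proof}

\subsection{Linearity and separability}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The complex $D_\Gamma$ is CAT(0) by Theorem~\ref{thm:CD}. Types of hyperplanes satisfy Assumption~\ref{ass}.\eqref{ass:type} by Lemma~\ref{lem:hyperplanes}.\eqref{it:param} and \eqref{it:cross}.

For $H=H(g,s)$, $H'=H(g',s')$ and $a\in\{1,\omega\}$, put
\[\theta^a(H,H')=\Theta^a(g^{-1}g')_{ss'}\in\mathcal O.\]
This is well defined by Lemma~\ref{lem:hyperplanes}.\eqref{it:param} and Lemma~\ref{lem:theta}, and it is $A_\Gamma$-invariant. Let $\nu(H,H')$ be $1$ if $s$ and $s'$ are distinct and not adjacent, and $0$ otherwise. Define
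\[\kappa(H,H')=\nu(H,H')+\sum_{a\in\{1,\omega\}}\ \sum_{\iota\colon\mathbb K\to\R}\iota\bigl(\theta^a(H,H')\bigr)^2,\]
where $\iota$ runs over the $d$ embeddings of $\mathbb K$. Each inner sum is a sum of real squares, and is also the trace of an algebraic integer. So $\kappa$ takes values in the non-negative integers, and it vanishes exactly where $\nu$, $\theta^1$ and $\theta^\omega$ all do.

Next we bound the rank. The entry $\Theta(g^{-1}g')_{ss'}$ is the product of a row of $\widehat{\Theta(g^{-1})}$, selected by $s$, with a column of $\widehat{\Theta(g')}$, selected by $s'$. After choosing a representative $g$ for each hyperplane, this shows that $\iota\circ\theta^a$ has rank at most $2|S|$. The kernel $\nu$ has rank at most $|S|$. Hence $\kappa$ has rank $r\le8d|S|^2+|S|$, and Assumption~\ref{ass}.\eqref{ass:rank} holds.

If $H$ and $H'$ are equal or cross, then by Lemma~\ref{lem:hyperplanes}.\eqref{it:cross} we may take $g=g'$, with $s$ and $s'$ equal or adjacent. Since $\Theta(1)=0$, we get $\kappa(H,H')=0$. This is Assumption~\ref{ass}.\eqref{ass:zero}.

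If $H$ and $H'$ osculate, we use Lemma~\ref{lem:hyperplanes}.\eqref{it:osc}. In the first case $\nu(H,H')=1$. In the second case $\theta^a(H,H')=\Theta^a(b)_{ss'}$, with $b\in A_J$ outside $A_{J-s}A_{J-s'}$, and this is non-zero for some $a$ by Proposition~\ref{prop:detection}. So Assumption~\ref{ass}.\eqref{ass:positive} holds.

The vertex $o$ has trivial stabiliser. Theorem~\ref{thm:criterion} therefore gives an embedding $\rho\colon A_\Gamma\to\GL_n(\Z)$, with $n\le8d|S|^2+2|S|\le10d|S|^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The congruence subgroup of level $p$ in $\GL_n(\Z)$ has finite index and is residually $p$. So $A_\Gamma$ is virtually residually $p$, and in particular residually finite. Being finitely generated, it is Hopfian.

Let $Y\subseteq S$ and $g\notin A_Y$, and let $v$ and $\ell_s$ be as in Theorem~\ref{thm:criterion}. By Lemma~\ref{lem:hyperplanes}.\eqref{it:parabolic}, some hyperplane of type $s\notin Y$ separates $o$ from $go$. By the same lemma and Theorem~\ref{thm:criterion}, the integer
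\[\ell_s(\rho(h)v)-\ell_s(v)\]
is zero for all $h\in A_Y$ and non-zero for $h=g$. Choose a prime $q$ not dividing its value at $g$. Then the image of $g$ in the finite group $\GL_n(\Z/q\Z)$ lies outside the image of $A_Y$.
\end{proof}

\begin{thebibliography}{HRSS22}

\bibitem[All02]{Allcock} D. Allcock, \emph{Braid pictures for Artin groups}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem[Big99]{Bigelow_Burau} S. Bigelow, \emph{The Burau representation is not faithful for $n=5$}, Geom. Topol. 3 (1999).

\bibitem[Big01]{Bigelow} S. Bigelow, \emph{Braid groups are linear}, J. Amer. Math. Soc. 14 (2001).

\bibitem[BMP19]{BMP} R. Blasco-Garc\'ia, C. Mart\'inez-P\'erez and L. Paris, \emph{Poly-freeness of even Artin groups of FC type}, Groups Geom. Dyn. 13 (2019).

\bibitem[Bru92]{Brunner} A. M. Brunner, \emph{Geometric quotients of link groups}, Topology Appl. 48 (1992).

\bibitem[Cha]{Charney_problems} R. Charney, \emph{Problems related to Artin groups}, problem list, American Institute of Mathematics.

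\bibitem[Cha00]{Charney_Tits} R. Charney, \emph{The Tits conjecture for locally reducible Artin groups}, Internat. J. Algebra Comput. 10 (2000).

\bibitem[CD95]{CharneyDavis} R. Charney and M. W. Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. 8 (1995).

\bibitem[CW02]{CohenWales} A. M. Cohen and D. B. Wales, \emph{Linearity of Artin groups of finite type}, Israel J. Math. 131 (2002).

\bibitem[DGK24]{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Combination theorems in convex projective geometry}, arXiv:2407.09439.

\bibitem[DJ00]{DavisJanuszkiewicz} M. W. Davis and T. Januszkiewicz, \emph{Right-angled Artin groups are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra 153 (2000).

\bibitem[Dig03]{Digne} F. Digne, \emph{On the linearity of Artin braid groups}, J. Algebra 268 (2003).

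\bibitem[DT26]{DoubaTsouvalas} S. Douba and K. Tsouvalas, \emph{Matrix entries, unipotents, and linearity of amalgams}, arXiv:2603.23969.

\bibitem[Gol24]{Goldman} K. Goldman, \emph{2-dimensional Shephard groups}, preprint, 2024.

\bibitem[Hag14]{Hagen} M. Hagen, \emph{Weak hyperbolicity of cube complexes and quasi-arboreal groups}, J. Topol. 7 (2014).

\bibitem[HMS24]{HMS} M. Hagen, A. Martin and A. Sisto, \emph{Extra-large type Artin groups are hierarchically hyperbolic}, Math. Ann. 388 (2024).

\bibitem[HRSS22]{HRSS} M. Hagen, J. Russell, A. Sisto and D. Spriano, \emph{Equivariant hierarchically hyperbolic structures for 3-manifold groups via quasimorphisms}, arXiv:2206.12244.

\bibitem[HW08]{HaglundWise} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[Hec36]{Hecke} E. Hecke, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch ihre Funktionalgleichung}, Math. Ann. 112 (1936).

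\bibitem[HW99]{HsuWise} T. Hsu and D. T. Wise, \emph{On linear and residual properties of graph products}, Michigan Math. J. 46 (1999).

\bibitem[Jan22]{Jankiewicz} K. Jankiewicz, \emph{Residual finiteness of certain 2-dimensional Artin groups}, Adv. Math. 405 (2022).

\bibitem[Kra02]{Krammer} D. Krammer, \emph{Braid groups are linear}, Ann. of Math. 155 (2002).

\bibitem[Man26]{Mangioni} G. Mangioni, \emph{A continuum of coarse medians for all mapping class groups and right-angled groups}, arXiv:2610.09162.

\bibitem[LX01]{LehrerXi} G. I. Lehrer and N. Xi, \emph{On the injectivity of the braid group in the Hecke algebra}, Bull. Austral. Math. Soc. 64 (2001).

\bibitem[PW14]{PrzytyckiWise} P. Przytycki and D. T. Wise, \emph{Graph manifolds with boundary are virtually special}, J. Topol. 7 (2014).

\bibitem[Sag95]{Sageev} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

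\bibitem[Sha79]{Shalen} P. B. Shalen, \emph{Linear representations of certain amalgamated products}, J. Pure Appl. Algebra 15 (1979).

\bibitem[Squ88]{Squier} C. C. Squier, \emph{Matrix representations of Artin groups}, Proc. Amer. Math. Soc. 103 (1988).

\bibitem[Vin71]{Vinberg} \`E. B. Vinberg, \emph{Discrete linear groups generated by reflections}, Math. USSR Izv. 5 (1971).

\bibitem[Wis26]{Wise} D. T. Wise, \emph{Linearity of graph manifold groups}, arXiv:2610.13801.

\bibitem[WY26]{WuYe} X. Wu and S. Ye, \emph{3-manifold groups are linear}, arXiv:2610.17608.

\end{thebibliography}
\end{document}
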